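\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vp}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Isolated Singularities of the Emden Equation\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer the following question about the equation $-\Delta u=e^u$ in $\R^3$.
\medskip

\noindent{\bf Question.} When must a solution in a punctured neighborhood of the origin satisfy $e^{u(x)}=O(|x|^{-2})$ as $x\to0$?
\medskip

\noindent Bidaut-V\'eron and V\'eron classified isolated singularities under this hypothesis. We prove that it always holds if the solution has no point mass at the origin, for instance if the solution is bounded below. For every negative point mass we construct a solution which violates it by an exponential factor. We also prove that stationary weak solutions have only isolated singularities, all of them asymptotically radial.
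\medskip

\noindent{\it Keywords}: Isolated singularity; Emden equation; Stationary solution
\end{abstract}

\section{Introduction and results}\label{sec1}

Let $u$ be a $C^2$ solution of
\begin{equation}\label{eq}
-\Delta u=e^u
\end{equation}
in a punctured neighborhood of the origin in $\R^3$, and let $\bar u(r)$ be its mean over the sphere $|x|=r$. By Lemma~\ref{rep} below, the limit
\[
\gamma(u)=-\lim_{r\to0^+}r\,\bar u(r)
\]
exists in $[0,\infty]$. It is finite exactly when $e^u$ is integrable near the origin. In that case the distribution $-\Delta u-e^u$ is $-4\pi\gamma(u)$ times the Dirac mass. This paper is concerned with the following question.
\medskip

\noindent{\bf Question 1.} For which $\gamma\in[0,\infty)$ does every such solution with $\gamma(u)=\gamma$ satisfy
\begin{equation}\label{bound}
e^{u(x)}=O(|x|^{-2})\quad\text{as}\quad x\to0\,?
\end{equation}

\begin{rem}
The functions
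\[
u_a(x)=\log\frac{2(1-|a|^2)}{(|x|-a\cdot x)^2},\qquad a\in\R^3,\quad |a|<1,
\]
solve \eqref{eq} in $\R^3\setminus\{0\}$ and have $\gamma(u_a)=0$. So \eqref{bound} cannot be improved. A solution with $\gamma(u)=\infty$ never satisfies \eqref{bound}.
\end{rem}

The interest of Question 1 comes from the following theorem of Bidaut-V\'eron and V\'eron \cite{BVV}. In stating it we use the classical fact that the smooth solutions of $\Delta\omega+e^\omega=2$ on $S^2$ are the restrictions of the functions $u_a$.

\begin{thm}[\cite{BVV}]\label{thmBVV}
Suppose a $C^2$ solution $u$ of \eqref{eq} in a punctured neighborhood of the origin in $\R^3$ satisfies \eqref{bound}. Then one of the following holds.
\begin{itemize}
\item[\rm(i)] The singularity is removable.
\item[\rm(ii)] $|x|u(x)$ tends to a finite negative limit as $x\to0$.
\item[\rm(iii)] $u(x)-u_a(x)\to0$ as $x\to0$, for some $a$ with $|a|<1$.
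\end{itemize}
\end{thm}

For positive solutions of $-\Delta u=u^p$, with $p>1$ at most the Sobolev exponent, the analog of \eqref{bound} is a theorem \cite{GS,CGS}. Equation \eqref{eq} is supercritical in $\R^3$. To our knowledge it has remained open whether the hypothesis \eqref{bound} can be dropped from Theorem~\ref{thmBVV}, even for positive solutions. The next two theorems show that the answer to Question 1 is $\gamma=0$.

\begin{thm}\label{thmA}
Let $u$ be a $C^2$ solution of \eqref{eq} in a punctured neighborhood of the origin in $\R^3$. Suppose $\gamma(u)=0$, as is the case when $u$ is bounded below. Then \eqref{bound} holds, and hence so does {\rm(i)} or {\rm(iii)} of Theorem~\ref{thmBVV}.
\end{thm}

The equation cannot be replaced here by the inequalities $0\le-\Delta u\le e^u$, whose positive solutions obey no pointwise bound at all \cite[Theorem 1.3]{T}.

\begin{thm}\label{thmB}
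For each $\gamma\in(0,\infty)$ there are a $C^\infty$ solution $u$ of \eqref{eq} in a punctured neighborhood of the origin in $\R^3$ and radii $r_j\to0$ such that $\gamma(u)=\gamma$ and
\begin{equation}\label{large}
u(x)=\frac{\gamma}{|x|}+2\log\frac1{|x|}+O(1)\quad\text{on the circles}\quad |x|=r_j,\ x_3=0.
\end{equation}
\end{thm}

For these solutions $e^u$ is not bounded by any power of $1/|x|$, and all three alternatives of Theorem~\ref{thmBVV} fail. We do not determine whether a weaker pointwise bound holds when $\gamma>0$.

We next consider singularities which are not assumed to be isolated. A \emph{weak solution} in an open set $\Omega\subset\R^3$ is a function $u\in H^1_{\rm loc}(\Omega)$ with $e^u\in L^1_{\rm loc}(\Omega)$ which satisfies \eqref{eq} in the sense of distributions. Put
\[
F=\tfrac12|\nabla u|^2-e^u,\qquad T=\nabla u\otimes\nabla u-F\,I.
\]
A weak solution is \emph{stationary} in $\Omega$ if $\int T:DX\,dx=0$ for all $X\in C_c^\infty(\Omega;\R^3)$. Classical solutions are stationary. The \emph{singular set} of $u$ consists of the points near which $u$ is not smooth.
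\medskip

\noindent{\bf Question 2.} How large can the singular set of a stationary solution be?
\medskip

Da Lio \cite{D} proved that its Hausdorff dimension is at most one; see \cite{DH} for refinements. The following answer is optimal because $\log(2/|x|^2)$ is stationary in $\R^3$.

\begin{thm}\label{thmC}
The singular set of a stationary solution $u$ of \eqref{eq} in an open set $\Omega\subset\R^3$ has no accumulation point in $\Omega$. At each singular point $x_0$,
\[
u(x)=\log\frac{2}{|x-x_0|^2}+o(1)\quad\text{as}\quad x\to x_0.
\]
\end{thm}

Theorems \ref{thmA} and \ref{thmC} both follow from Theorem~\ref{main} in Section~\ref{sec3}. Theorem~\ref{thmB} is proved in Section~\ref{sec4}.

Singular solutions of \eqref{eq} in dimension three were constructed in \cite{R}, and partial regularity of stable solutions was studied in \cite{W}. Solutions concentrating on finitely many circles arise in \cite{WYZ}. Infinitely many bubbles accumulating at an isolated singularity appear in \cite{TZ,DYY}, for the scalar curvature equation with a suitably chosen coefficient.

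Parts of our proofs are in the spirit of Taliaferro's work on polyharmonic inequalities \cite{T}. There a representation formula comes with a convergent integral. This integral is small on suitable balls about hypothetical blow-up points, and a finite iteration of potential estimates gives a contradiction. Counterexamples are obtained by adding a multiple of the fundamental solution to the potential of a lacunary sequence of narrow bumps.

In our setting the integral of $e^u$ is too weak, and its role is taken by the integral of $|x|^{-3}(x\cdot\nabla u+2)^2$. The iteration is performed on the exponent of exponential integrability (Lemma~\ref{reg}). The bumps are rings, whose sizes and positions are dictated by the equation.

We also use a form of the monotonicity formula of \cite{D}, which follows \cite{P}; the symmetrization device familiar from vortex dynamics \cite{S}; Hedberg's argument \cite{H}, to get an estimate of Brezis--Merle type \cite{BM}; the cone splitting idea of \cite{CN}; and the nondegeneracy of the planar Liouville bubble, as in \cite{BP}.

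\section{Preliminary results}\label{sec2}

We write $B_r=B_r(0)$ and $\Gamma(x)=1/(4\pi|x|)$, and we denote by $\bar u(y,r)$ the mean of $u$ over $\partial B_r(y)$. The letters $C$ and $c$ stand for positive constants. If $u$ solves \eqref{eq}, then so does
\begin{equation}\label{scale}
v(z)=u(y+rz)+2\log r.
\end{equation}

\begin{lem}\label{rep}
Let $u$ be a $C^2$ solution of \eqref{eq} in $B_2\setminus\{0\}$. Then $\gamma=\gamma(u)$ exists in $[0,\infty]$, and it is finite if and only if $e^u\in L^1(B_1)$. In that case
\begin{equation}\label{repr}
u=\Gamma*(e^u1_{B_1})+h-\frac\gamma{|x|}\quad\text{in}\quad B_1\setminus\{0\},
\end{equation}
where $h$ is harmonic in $B_1$. If $\gamma=0$ then $u\in H^1(B_1)$, and $u$ is a weak solution in $B_1$.
\end{lem}

\begin{proof}
We have $r^2\bar u'(r)=\bar u'(1)+\frac1{4\pi}\int_{r<|x|<1}e^u$. Hence $r^2\bar u'(r)$ has a limit $\gamma\in(-\infty,\infty]$, which is finite exactly when $e^u\in L^1(B_1)$, and $r\bar u(r)\to-\gamma$. If $\gamma$ were negative, Jensen's inequality would give $e^u\notin L^1(B_1)$. Thus $\gamma\ge0$.

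Suppose $\gamma<\infty$. Let $d\mu=e^u1_{B_1}dx$ and $N=\Gamma*\mu$. The function $u-N$ is harmonic in $B_1\setminus\{0\}$ and is at most $u$. The mean value property and Jensen's inequality on $B_{|x|/2}(x)$ give $(u-N)(x)\le C-3\log|x|\le C+3/|x|$ for small $x$. By B\^ocher's theorem, $u-N$ is a harmonic function plus a multiple of $1/|x|$. Since $r\bar N(r)\to0$, we get \eqref{repr}.

Now let $\gamma=0$, and let $X$ be a Lipschitz vector field with compact support in $B_1\setminus\{0\}$. Then $\int X\cdot\nabla u\,d\mu=-\int\dv X\,d\mu$. Inserting \eqref{repr} and symmetrizing, we obtain
\begin{equation}\label{virial}
\frac1{8\pi}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^3}\,d\mu(x)\,d\mu(y)=\int(\dv X+X\cdot\nabla h)\,d\mu.
\end{equation}
Take $X=\eta(x)(1-\vp/|x|)_+\,x$, where $\eta\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. These fields are uniformly Lipschitz, so the right side of \eqref{virial} stays bounded as $\vp\to0$. So does the part of the left side outside $B_{1/2}\times B_{1/2}$, because $N$ is bounded on $B_1\setminus B_{1/2}$.

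On $B_{1/2}$ the field $X$ is the gradient of the convex function $\frac12(|x|-\vp)_+^2$. Hence on $B_{1/2}\times B_{1/2}$ the integrand is nonnegative, and it tends to $1/|x-y|$. Fatou's lemma yields $\int|\nabla N|^2=\int N\,d\mu<\infty$. The last assertion now follows from \eqref{repr}.
\end{proof}

For a weak solution $u$ we define
\begin{align*}
W(y,r)&=\frac1r\int_{B_r(y)}F\,dx+8\pi\big(\bar u(y,r)+2\log r\big),\\
J(y,r_1,r_2)&=\int_{r_1<|x-y|<r_2}\frac{((x-y)\cdot\nabla u+2)^2}{|x-y|^3}\,dx.
\end{align*}
Both are invariant under \eqref{scale}.

\begin{lem}\label{mono}
Suppose $u\in H^1(B_1)$ is a weak solution in $B_1$ with $e^u\in L^1(B_1)$, and $u$ is stationary in $B_1\setminus\{0\}$. Then there is $P\in\R^3$ such that
\[
\big|W(y,r_2)-W(y,r_1)-J(y,r_1,r_2)\big|\le|P|
\]
whenever $0<r_1<r_2<1-|y|$.
\end{lem}

\begin{proof}
If $X\in C_c^\infty(B_1;\R^3)$ vanishes at the origin, then cutting it off near the origin keeps $DX$ bounded. Since $T\in L^1(B_1)$, this gives $\int T:DX=0$. Hence there is $P$ such that $\int T:DX=P\cdot X(0)$ for every $X\in C_c^\infty(B_1;\R^3)$.

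Take $X=\phi(|x-y|)(x-y)$ and let $\phi$ tend to $1_{[0,r]}$. Write $B=B_r(y)$, and let $u_r$ be the radial derivative about $y$. Since $\operatorname{tr}T=2e^u-F$, we find for a.e.\ $r$ that
\[
r\int_{\partial B}F-\int_BF=r\int_{\partial B}u_r^2-2\int_Be^u-1_{\{r>|y|\}}P\cdot y.
\]
Also $\int_Be^u=-\int_{\partial B}u_r=-4\pi r^2\partial_r\bar u(y,r)$. Therefore
\[
\partial_rW(y,r)=\frac1{r^3}\int_{\partial B}(ru_r+2)^2-1_{\{r>|y|\}}\frac{P\cdot y}{r^2},
\]
and integration proves the lemma.
\end{proof}

\begin{lem}\label{exp}
Let $\mu$ be a nonnegative measure on $B_1$ with $\mu(B_s(x))\le4\pi as$ whenever $B_s(x)\subset B_1$. If $q>0$, $qa<2$ and $0<\theta<1$, then
\[
\int_{B_\theta}e^{q\,\Gamma*\mu}\,dx\le C(a,q,\theta).
\]
\end{lem}

\begin{proof}
For $x\in B_\theta$ let $M(x)=(1-\theta)^{-2}+\sup_{s>0}s^{-3}\mu(B_s(x))$. Splitting the following integral at $s=M(x)^{-1/2}$ and at $s=1-\theta$, we get
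\[
\Gamma*\mu(x)=\int_0^\infty\frac{\mu(B_s(x))}{4\pi s^2}\,ds\le\frac a2\log M(x)+C.
\]
By the maximal inequality, $|\{x\in B_\theta:M(x)>t\}|\le C/t$. Thus $\int_{B_\theta}M^{qa/2}\le C$.
\end{proof}

\begin{lem}\label{reg}
There are absolute constants $K$ and $C$ with the following property. If $u$ is a weak solution in $B_R(x_0)$, and $W(y,r)\le-K$ whenever $\overline{B_r(y)}\subset B_R(x_0)$, then $u$ is smooth near $x_0$ and $R^2e^{u(x_0)}\le C$.
\end{lem}

\begin{proof}
We may assume $B_R(x_0)=B_1$. Put
\[
m(y,r)=\frac1{4\pi r}\int_{B_r(y)}e^u\,dx,\qquad\theta=0.98.
\]
In Steps 1 and 2 we fix a ball with $B_{3r}(y)\subset B_1$, define $v$ by \eqref{scale}, and let $-L$ be the mean of $v$ over $\partial B_1$.
\medskip

\noindent{\bf Step 1.} We claim that, if $K$ is large,
\begin{equation}\label{energy}
L\ge\frac K{16\pi}\quad\text{and}\quad\int_{B_1}|\nabla v|^2\le17\pi L.
\end{equation}
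Let $G(s)=\int_{B_s}|\nabla v|^2$. For a.e.\ $s\in(1,2)$ we have $\int_{B_s}e^v=-\int_{\partial B_s}v_r\le C\sqrt{G'(s)}$ and $|\bar v(0,s)+L|\le C\sqrt{G(s)}$. Hence $W(y,sr)\le-K$ implies
\begin{equation}\label{ode}
\frac{G(s)}s\le16\pi L-2K+C\sqrt{G(s)}+C\sqrt{G'(s)}.
\end{equation}
Let $0<\eta<1$. The function $\arctan(\eta^3G)$ increases by at most $\pi/2$, so its derivative is at most $2/\eta$ on a subset of $(1,1+\eta)$ of positive measure. On this subset $G'\le2\eta^{-4}+2\eta^2G^2$, and \eqref{ode} gives
\[
\Big(\frac1{1+\eta}-C\eta\Big)G(s)\le16\pi L-2K+C_\eta.
\]
Fix $\eta$ so that the factor on the left is at least $16/17$, and take $K\ge C_\eta$. Then $\frac{16}{17}G(1)\le16\pi L-K$, which proves \eqref{energy}.
\medskip

\noindent{\bf Step 2.} Suppose either that $q=0$, or that $q>0$, $qa<2$, and $m\le a$ on all balls contained in $B_r(y)$. In this step constants may depend on $q$ and $a$.

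By \eqref{energy} and the Sobolev--Poincar\'e inequality, $\|v+L\|_{L^6(B_1)}\le C\sqrt L$. Write $v=\Gamma*(e^v1_{B_1})+h$. Then $h$ is harmonic in $B_1$ and $h\le v$. The mean value property gives the first of the following estimates, and then Lemma~\ref{exp} gives the second:
\begin{equation}\label{expint}
h+L\le C\sqrt L\ \text{ in }B_\theta,\qquad\int_{B_\theta}e^{q(v+L)}\le Ce^{C\sqrt L}.
\end{equation}
We claim that if also $q<1$, and $K$ is large, then
\begin{equation}\label{improve}
m(y,\theta r)\le\tfrac92(1-q).
\end{equation}

Let $\varphi=(v+L-L^{3/4})_+$. Then $\int_{B_1}\varphi^2\le L^{-3}\int_{B_1}|v+L|^6\le C$. Take a cutoff $\zeta\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_\theta$. Testing the equation with $\zeta\min\{\varphi,k\}$ and letting $k\to\infty$, we obtain from \eqref{energy} that
\[
\int_{B_\theta}\varphi\,e^v\le17\pi L+C\sqrt L.
\]
Let $\tau=\theta L/(1-q)$. We use this estimate where $v+L>\tau$, and \eqref{expint} where $v+L\le\tau$. The result is
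\[
\int_{B_\theta}e^v\le\frac{17\pi L+C\sqrt L}{\tau-L^{3/4}}+Ce^{-L+(1-q)\tau+C\sqrt L}=\frac{17\pi(1-q)}\theta+o(1)
\]
as $L\to\infty$. Since $17/(4\theta^2)<9/2$ and $L\ge K/(16\pi)$, this proves \eqref{improve}.
\medskip

\noindent{\bf Step 3.} Let
\[
q_0=0,\quad q_1=\tfrac37,\quad q_2=\tfrac34,\quad q_3=\tfrac{12}7,
\]
and put $a_i=\frac92(1-q_i)$ for $i=0,1,2$. Then $q_{i+1}a_i=27/14<2$. If $B_s(y)\subset B_{4^{-i-1}}$, then $B_{3s/\theta}(y)\subset B_{4^{-i}}$. So, for $K$ large, three successive applications of \eqref{improve} show for $i=0,1,2$ that $m\le a_i$ on all balls contained in $B_{4^{-i-1}}$.

Finally, apply \eqref{expint} with $y=0$, $r=4^{-3}$, $a=a_2$ and $q=q_3$. It gives $h\le C$ in $B_\theta$ and $\int_{B_\theta}e^{q_3v}\le C$. Since $q_3>3/2$ and $\int_{B_1}e^v\le4\pi a_2$, H\"older's inequality bounds $\Gamma*(e^v1_{B_1})$ in $B_{1/2}$. Thus $v\le C$ in $B_{1/2}$, and elliptic regularity completes the proof.
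\end{proof}

The next lemma says that a stationary solution cannot resemble $-2\log\sqrt{z_1^2+z_2^2}$.

\begin{lem}\label{cone}
Let $\mathcal A=\{1<|z|<2\}$. There is an absolute constant $\vp_0>0$ such that
\[
\int_{\mathcal A}\big[(z\cdot\nabla v+2)^2+(\mathbf e\cdot\nabla v)^2\big]\,dz\ge\vp_0
\]
for every stationary solution $v$ in $\mathcal A$ and every unit vector $\mathbf e$.
\end{lem}

\begin{proof}
We may assume that $\mathbf e$ is the third coordinate vector and that the integral, which we call $\vp$, is at most $1$. Write $z=(z',z_3)$ and $\rho=|z'|$. Then $v_3=\partial_3v$ and $\rho v_\rho+2$ have norm $O(\sqrt\vp)$ in $L^2(\mathcal A)$.

Fix a smooth nonincreasing function $\phi(\rho)$, equal to $1$ near $0$ and supported in $[0,1)$. Fix also a smooth $\chi(z_3)\ge0$, supported in $(1,3/2)$, with integral $1$. Put $\tilde\phi=2\phi+\rho\phi'$. Testing the equation with $\tilde\phi\chi$ gives
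\begin{equation}\label{c1}
\int e^v\tilde\phi\chi=\int\rho v_\rho\,\frac{\tilde\phi'}\rho\,\chi+\int v_3\tilde\phi\chi'=4\pi\tilde\phi(0)+O(\sqrt\vp)=8\pi+O(\sqrt\vp).
\end{equation}
Stationarity with $X=\phi\chi\,(z',0)$, whose divergence is $\tilde\phi\chi$, gives
\begin{align}
\int e^v\tilde\phi\chi&=\int\chi\rho|\phi'|\Big(v_\rho^2-\frac12|\nabla_{z'}v|^2\Big)-\int\phi\chi'\rho v_\rho v_3+\frac12\int\tilde\phi\chi v_3^2\notag\\
&\le\frac12\int\chi\frac{|\phi'|}\rho(\rho v_\rho)^2+O(\sqrt\vp)=4\pi+O(\sqrt\vp).\label{c2}
\end{align}
For small $\vp$, \eqref{c1} and \eqref{c2} are incompatible.
\end{proof}

\section{Proofs when there is no point mass}\label{sec3}

Theorems \ref{thmA} and \ref{thmC} will be deduced from the following result.

\begin{thm}\label{main}
Suppose $u\in H^1(B_1)$ is a weak solution of \eqref{eq} in $B_1$ with $e^u\in L^1(B_1)$, and $u$ is stationary in $B_1\setminus\{0\}$. Then $u$ is smooth in a punctured neighborhood of the origin and satisfies \eqref{bound}.
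\end{thm}

\begin{proof}
Let $K$ be as in Lemma~\ref{reg}. Suppose there is $\sigma\in(0,1/2)$ such that $W(x,r)\le-K$ whenever $0<|x|<\sigma$ and $r\le\sigma|x|$. Then the theorem follows by applying Lemma~\ref{reg} in $B_{\sigma|x|/2}(x)$ for each $x$ with $0<|x|<\sigma/2$.

If there is no such $\sigma$, there are points $x_j\ne0$ and radii $\lambda_j>0$ with
\[
x_j\to0,\qquad\lambda_j/|x_j|\to0,\qquad W(x_j,\lambda_j)>-K.
\]
We show that this is impossible.

The numbers $W(x_j,1/2)$ are bounded, because $u\in H^1(B_1)$ and $e^u\in L^1(B_1)$. So Lemma~\ref{mono} gives
\begin{equation}\label{J1}
J(x_j,\lambda_j,1/2)\le C_0,
\end{equation}
with $C_0$ independent of $j$. By Fatou's lemma $J(0,0,1/2)\le C_0$, and therefore
\begin{equation}\label{J2}
J(0,0,2|x_j|)\to0\quad\text{as}\quad j\to\infty.
\end{equation}

Fix an integer $n\ge3$. For large $j$ we have $\lambda_j<2^{-2n}|x_j|$. By \eqref{J1} there is then an integer $k=k_j\in[n,2n)$ such that $s=2^{-k}|x_j|$ satisfies $J(x_j,s,2s)\le C_0/n$. The function $v(z)=u(x_j+sz)+2\log s$ is a stationary solution in $\mathcal A$, and
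\begin{equation}\label{h1}
\int_{\mathcal A}(z\cdot\nabla v+2)^2\,dz\le\frac{8C_0}n.
\end{equation}
Let $\mathbf e=x_j/|x_j|$. At the point $x=x_j+sz$ we have $x\cdot\nabla u=(2^k\mathbf e+z)\cdot\nabla v$. Hence, by \eqref{J2},
\begin{equation}\label{h2}
\int_{\mathcal A}\big((2^k\mathbf e+z)\cdot\nabla v+2\big)^2\,dz\le2^{6n}J(0,0,2|x_j|)\to0\quad\text{as}\quad j\to\infty.
\end{equation}
Subtracting the functions in \eqref{h1} and \eqref{h2}, we find $\int_{\mathcal A}(\mathbf e\cdot\nabla v)^2\le16C_0/n+o(1)$. If $n>24C_0/\vp_0$ and $j$ is large, this and \eqref{h1} contradict Lemma~\ref{cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
After scaling, $u$ is a solution in $B_2\setminus\{0\}$ with $\gamma(u)=0$. By Lemma~\ref{rep} it satisfies the hypotheses of Theorem~\ref{main}, so \eqref{bound} holds. Alternative (ii) of Theorem~\ref{thmBVV} is excluded because $\gamma(u)=0$.
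\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
After translation and scaling, Theorem~\ref{main} applies at every point of $\Omega$. This proves the first assertion.

Let $x_0=0$ be a singular point. There is no point mass at $0$, so Theorem~\ref{thmA} gives $u-u_a\to0$ for some $a$. By elliptic estimates, $u(rz)+2\log r\to u_a(z)$ in $C^1_{\rm loc}(\R^3\setminus\{0\})$ as $r\to0$.

Stationarity, with fields $X$ that are constant near the origin, gives $\int_{\partial B_r}T\nu=0$ for small $r$, where $\nu$ is the outer normal. This integral is invariant under \eqref{scale}, so it also vanishes for $u_a$.

On $S^2$ put $t=a\cdot\nu$ and $\omega=u_a|_{S^2}$, and let $\nabla_S$ be the tangential gradient. Then $\nabla_S\omega=2\nabla_St/(1-t)$. The equation $\Delta\omega+e^\omega=2$ gives $\int e^\omega t=\int\nabla_S\omega\cdot\nabla_St$. Thus for $u_a$ we have
\[
\int_{S^2}a\cdot T\nu=\int_{S^2}\Big(-2\nabla_S\omega\cdot\nabla_St-\frac t2|\nabla_S\omega|^2+e^\omega t\Big)=-2\int_{S^2}\frac{|\nabla_St|^2}{(1-t)^2}.
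\]
Hence $a=0$.
\end{proof}

\section{Proofs when there is a point mass}\label{sec4}

We now prove Theorem~\ref{thmB}. The density $e^u$ will concentrate on circles, with the planar Liouville bubble as its cross section. To leading order, the field of $-\gamma/|x|$ balances the tension of such a circle whatever its radius. The terms of the next order force consecutive radii to have ratio close to $e^{-2\pi}$.

For $y\in\R^2$ let
\[
U(y)=\log\frac8{(1+|y|^2)^2},\qquad Z(y)=\frac{y_1}{1+|y|^2},\qquad\ell(y)=\log(e+|y|),
\]
and define
\[
\N f(y)=-\frac1{2\pi}\int_{\R^2}\log|y-y'|\,f(y')\,dy',\qquad\K\phi=\N(e^U\phi).
\]
Then $\int e^U=8\pi$ and $\N e^U=U-\log8$. Let $H$ be the Hilbert space of functions in $L^2(\R^2,e^Udy)$ which are even in $y_2$.

\begin{lem}\label{lin}
There is a bounded linear operator $S\colon H\to H$ such that $(I-\K)Sg=g$ whenever $g\perp Z$, and $|Sg|\le C\|g\|_\infty\,\ell$ for every bounded $g\in H$.
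\end{lem}

\begin{proof}
The operator $\K$ is self-adjoint and Hilbert--Schmidt on $H$. By the Cauchy--Schwarz inequality, $|\K\phi|\le C\|\phi\|_H\,\ell$. If $|\phi|\le C\ell$ and $\int e^U\phi=0$, then $\K\phi\to0$ at infinity.

The bounded solutions in $H$ of $\Delta\phi+e^U\phi=0$ are the combinations of $Z$ and $Z_0=(1-|y|^2)/(1+|y|^2)$, because stereographic projection turns them into spherical harmonics of degree one. Liouville's theorem gives $(I-\K)Z=0$ and $(I-\K)Z_0=-1$.

Suppose $\phi=\K\phi$. Pairing with $Z_0$ shows that $\int e^U\phi=0$. Then $\phi$ solves $\Delta\phi+e^U\phi=0$ and tends to zero at infinity, so it is a multiple of $Z$. Thus the kernel of $I-\K$ is spanned by $Z$.

Let $\Pi$ be the orthogonal projection onto $Z^\perp$. By the Fredholm alternative we may define $S=((I-\K)|_{Z^\perp})^{-1}\Pi$. The pointwise bound follows from $Sg=\K Sg+\Pi g$.
\end{proof}

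\begin{proof}[Proof of Theorem \ref{thmB}]
Replacing $u(x)$ by $u(x/\lambda)-2\log\lambda$ multiplies $\gamma$ by $\lambda$. So it suffices to construct $u$ in $B_1\setminus\{0\}$ for one large $\gamma$.

All functions of $x$ below depend only on $\xi=(\rho,x_3)$, where $\rho=\sqrt{x_1^2+x_2^2}$, and are even in $x_3$. Define
\[
V(y)=\frac1{4\pi}\int_{\R^2}(y_1-y_1')\log|y-y'|\,e^{U(y')}dy'.
\]
Then $V(0)=0$ and $|V|\le C(1+|y|)\ell$. We fix the constants
\[
\kappa=\frac{\int VZe^U}{\int y_1Ze^U},\qquad a_*=\log8-1-\frac\kappa2,\qquad c_*=2a_*+4\pi-3\log8.
\]

\noindent{\bf Step 1. The unknowns.} Let $\mathcal C$ be the set of all $((a_j,b_j,\phi_j)_{j\ge1},\psi)$ such that
\begin{itemize}
\item $a_j,b_j\in[-1,1]$;
\item $\phi_j\in H$ and $|\phi_j|\le\ell$;
\item $\psi$ is a function on $\overline{B_1}$, with the above symmetries, whose supremum norm and Lipschitz constant are at most $1/\gamma$.
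\end{itemize}
This is a closed convex subset of the Fr\'echet space $(\R^2\times H)^{\mathbb N}\times C(\overline{B_1})$. Given a point of $\mathcal C$, put
\begin{gather*}
r_j=e^{b_j-2\pi j},\qquad\delta_j=\exp\Big(a_*+a_j-\frac\gamma{2r_j}\Big),\qquad\vp_j=\delta_jr_j,\\
R_j=\delta_j^{-2/5},\qquad\Lambda_j=\log\frac8{\delta_j},\qquad\Phi_j=\delta_j^{11/20}\phi_j.
\end{gather*}
Let $\xi_j=(r_j,0)$, $d_j(x)=|\xi-\xi_j|$ and $\Omega_j=\{x:d_j(x)<\vp_jR_j\}$. Define
\[
f_j(x)=\vp_j^{-2}e^{U(y)+\Phi_j(y)}\quad\text{if}\quad\xi=\xi_j+\vp_jy,\ |y|<R_j,
\]
and $f_j=0$ outside the solid torus $\Omega_j$. Finally, let
\begin{equation}\label{ansatz}
u=c_*-\frac\gamma{|x|}+\psi+\sum_{j\ge1}\Gamma*f_j.
\end{equation}

From now on $\gamma$ is large, $o(1)$ refers to $\gamma\to\infty$, and all estimates are uniform in $j$ and on $\mathcal C$. For each fixed $\sigma>0$ we have $\sum_jr_j^{-1}\delta_j^\sigma=O(e^{-c\gamma})$. Also $|\Phi_j|\le\delta_j^{1/2}$ for $|y|<R_j$, and
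\begin{equation}\label{mass}
\int f_j\,dx=16\pi^2r_j\big(1+O(\delta_j^{1/2})\big),\qquad|x|=r_j\big(1+O(\delta_j^{3/5})\big)\ \text{ in }\Omega_j.
\end{equation}

\noindent{\bf Step 2. Distant rings.} Suppose $d_k(x)\ge r_k/10$. Then $|x-x'|\ge c\max\{|x|,r_k\}$ for $x'\in\Omega_k$. By \eqref{mass},
\[
\Gamma*f_k(x)\le\begin{cases}4\pi+C|x|/r_k+C\delta_k^{1/2},&\text{if }r_k\ge|x|,\\ Cr_k/|x|,&\text{if }r_k<|x|.\end{cases}
\]
In particular, the series in \eqref{ansatz} converges locally uniformly away from the origin. At most $(1-\log|x|)/(2\pi)$ indices satisfy $r_k\ge|x|$. Hence
\begin{equation}\label{far}
\sum_{k:\,d_k(x)\ge r_k/10}\Gamma*f_k(x)\le-2\log|x|+C\quad\text{for}\quad0<|x|\le1.
\end{equation}

Let $w_j=\sum_{k\ne j}\Gamma*f_k$. In the same way, $|D^2w_j|\le Cr_j^{-2}$ in $\Omega_j$. Put
\[
E_j=w_j(\xi_j)-4\pi(j-1),\qquad E_j'=r_j\,\partial_\rho w_j(\xi_j).
\]
For $k\ne j$, the ratio $s_k=\min\{r_j/r_k,r_k/r_j\}$ is at most $e^{2-2\pi|j-k|}$. So $s_k<0.014$ and $\sum_{k\ne j}s_k<0.028$. By \eqref{mass}, the $k$th ring contributes at most $4\pi s_k(1-s_k)^{-2}+O(\delta_k^{1/2})$ in absolute value to each of $E_j$ and $E_j'$. Therefore
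\begin{equation}\label{E}
|E_j|\le\tfrac12,\qquad|E_j'|\le\tfrac12.
\end{equation}

\noindent{\bf Step 3. The nearest ring.} In this step we often omit the index $j$. Integration over the angle gives $\Gamma*f_j=\int Q(\xi,\xi')f_j(\xi')\,d\xi'$, where
\[
Q(\xi,\xi')=\frac1{4\pi}\sqrt{\frac{\rho'}\rho}\int_0^{2\pi}\frac{d\vartheta}{\sqrt{\sigma^2+4\sin^2(\vartheta/2)}},\qquad\sigma=\frac{|\xi-\xi'|}{\sqrt{\rho\rho'}}.
\]
If $\xi$ and $\xi'$ are within $r/10$ of $\xi_j$, the classical expansion of this complete elliptic integral yields
\begin{equation}\label{kernel}
2\pi Q=\sqrt{\frac{\rho'}\rho}\,\Big(\log\frac8\sigma+O\Big(\sigma^2\log\frac1\sigma\Big)\Big).
\end{equation}
In particular, $2\pi Q\le\log(r/|\xi-\xi'|)+C$. We use $|\Phi|\le\delta^{1/2}$ and the mean value property of the logarithm to deduce that
\begin{equation}\label{near}
\Gamma*f_j(x)\le4\log\frac{r_j}{d_j(x)}+C\quad\text{if}\quad\vp_jR_j\le d_j(x)<r_j/10.
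\end{equation}

Now let $\xi=\xi_j+\vp y$ and $\xi'=\xi_j+\vp y'$, with $|y|,|y'|<R$. Since $\delta^2R^2=\delta^{6/5}$, \eqref{kernel} becomes
\begin{align*}
2\pi Q={}&\Lambda-\log|y-y'|+\frac\delta2\Big[(y_1'-y_1)(\Lambda-\log|y-y'|)+y_1+y_1'\Big]\\
&+O\Big(\delta^{6/5}\big(\Lambda+\big|\log|y-y'|\big|\big)\Big).
\end{align*}
We integrate this against $e^{U+\Phi}/(2\pi)$ over $|y'|<R$, term by term.
\begin{itemize}
\item The term $\Lambda$ gives $4\Lambda$ plus a constant of size $o(1)$.
\item The term $-\log|y-y'|$ gives $\N(1_{|y|<R}\,e^{U+\Phi})$. The function $\N(1_{|y|>R}\,e^U)$ is constant in the disc $|y|<R$, and of size $o(1)$. The part of $\K\Phi$ coming from $|y'|>R$ is $O(\delta^{11/20}R^{-2}\Lambda^2)$. The quadratic remainder in $e^\Phi$ contributes $O(\delta^{11/10}\Lambda^3)$. So this term gives $U-\log8+\K\Phi+O(\delta^{21/20})$ plus a constant of size $o(1)$.
\item In the bracket, replacing $1_{|y'|<R}\,e^{U+\Phi}$ by $e^U$ costs $O(\delta\Lambda^2(\delta^{11/20}R+R^{-1}))$. So this term gives $\delta[2(1-\Lambda)y_1+V(y)]+O(\delta^{21/20})$.
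\item The remainder gives $O(\delta^{21/20})$.
\end{itemize}
The other terms of \eqref{ansatz} satisfy, in $\Omega_j$,
\begin{gather*}
-\frac\gamma{|x|}=-\frac\gamma r+\frac\gamma r\,\delta y_1+O(\Lambda\delta^{6/5}),\qquad\psi=\psi(\xi_j)+O(\delta|y|/\gamma),\\
w_j=4\pi(j-1)+E_j+\delta E_j'y_1+O(\delta^{6/5}).
\end{gather*}

Define a constant $A_j$ and a function $g_j$ by
\begin{equation}\label{inner}
u(\xi_j+\vp_jy)+2\log\vp_j=U(y)+\K\Phi_j(y)+A_j+g_j(y)\quad\text{for}\quad|y|<R_j,
\end{equation}
together with $g_j(0)=0$ and $g_j=0$ for $|y|\ge R_j$. We have $2\Lambda-\gamma/r=2\log8-2a_*-2a_j$ and $\log\vp=b_j-2\pi j+\log8-\Lambda$. By the choice of $a_*$ and $c_*$, the above expansions give
\begin{align}
A_j&=2b_j-2a_j+E_j+o(1),\label{A}\\
g_j(y)&=\delta_j\big[(2a_j-\kappa+E_j')y_1+V(y)\big]+O\big(\delta_j^{21/20}+\delta_j|y|/\gamma\big)\quad\text{for}\quad|y|<R_j.\notag
\end{align}
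Consequently, by the choice of $\kappa$,
\begin{equation}\label{Ap}
\|g_j\|_\infty\le C\delta_j^{3/5}\Lambda_j,\qquad A_j':=\frac{\int g_jZe^U}{\delta_j\int y_1Ze^U}=2a_j+E_j'+o(1).
\end{equation}

\noindent{\bf Step 4. Outside the rings.} Let $f_0=e^u$ in $B_1\setminus\bigcup_j\Omega_j$, and $f_0=0$ elsewhere. The sets $\{d_j<r_j/10\}$ are disjoint. Outside all of them, \eqref{far} gives $f_0\le C|x|^{-2}e^{-\gamma/|x|}$. In the $j$th one, \eqref{far} and \eqref{near} give
\[
f_0\le C|x|^{-2}e^{-\gamma/|x|}(r_j/d_j)^4.
\]
If $d_j\le\delta_j^{1/10}r_j$, then $e^{-\gamma/|x|}\le C\delta_j^2$. Otherwise $(r_j/d_j)^4\le\delta_j^{-2/5}\le Ce^{\gamma/(2|x|)}$. Thus
\begin{equation}\label{f0}
f_0\le C|x|^{-2}e^{-\gamma/(2|x|)}+C\sum_{j\ge1}\frac{\vp_j^2}{d_j^4}\,1_{\{\vp_jR_j\le d_j<r_j/10\}}.
\end{equation}
The integral of $|x-x'|^{-2}$, with respect to arc length, over the circle with coordinates $\xi'$ is at most $2\pi/|\xi-\xi'|$. So the $j$th term of the sum contributes at most $C\vp_j^2(\vp_jR_j)^{-3}=Cr_j^{-1}\delta_j^{1/5}$ to $\int|x-x'|^{-2}f_0(x')\,dx'$. It follows that
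\begin{equation}\label{outer}
|\Gamma*f_0|+|\nabla\Gamma*f_0|\le Ce^{-c\gamma}\quad\text{in}\quad\overline{B_1}.
\end{equation}

\noindent{\bf Step 5. The fixed point.} Define a map on $\mathcal C$ by
\[
\tilde a_j=a_j-\frac{A_j'}2,\qquad\tilde b_j=b_j-\frac{A_j+A_j'}2,\qquad\tilde\phi_j=\delta_j^{-11/20}Sg_j,\qquad\tilde\psi=\Gamma*f_0.
\]
By \eqref{E}, \eqref{A} and \eqref{Ap}, we have $|\tilde a_j|\le\frac14+o(1)$ and $|\tilde b_j|\le\frac12+o(1)$. By Lemma~\ref{lin} and \eqref{Ap}, we have $|\tilde\phi_j|\le C\delta_j^{1/20}\Lambda_j\,\ell$. Together with \eqref{outer}, this shows that $\mathcal C$ is mapped into itself when $\gamma$ is large. We fix such a $\gamma$.

The map is continuous. Indeed, along a convergent sequence in $\mathcal C$, each $f_k$ with $k\ge1$ converges in measure and is uniformly bounded. By Step 2, $u$ converges locally uniformly in $\overline{B_1}\setminus\{0\}$. Hence $A_j$ and $A_j'$ converge, and $g_j$ converges in $H$. Also $f_0$ converges a.e., and boundedly away from the origin. By \eqref{f0}, the part of $f_0$ in a small ball about the origin contributes uniformly little to $\tilde\psi$. So $\tilde\psi$ converges uniformly.

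The image of the map is relatively compact. Indeed, for fixed $j$ the radii $R_j$ range over a compact interval, and the functions $g_j$ are bounded and uniformly Lipschitz on $|y|<R_j$. So they form a relatively compact subset of $H$. The admissible functions $\psi$ form a compact set by the Arzel\`a--Ascoli theorem.

The Schauder--Tychonoff theorem now provides a fixed point. At this point $A_j=A_j'=0$. Hence $g_j\perp Z$, and Lemma~\ref{lin} gives $\Phi_j=\K\Phi_j+g_j$. Then \eqref{inner} says that $f_j=e^u$ in $\Omega_j$. Since $\psi=\Gamma*f_0$, we conclude that
\[
u=c_*-\frac\gamma{|x|}+\Gamma*(e^u1_{B_1})\quad\text{in}\quad B_1\setminus\{0\},
\]
with $e^u\in L^1(B_1)$. The function $u$ is locally bounded in $B_1\setminus\{0\}$. It is therefore a smooth solution of \eqref{eq} there, and $\gamma(u)=\gamma$. Finally,
\[
u(\xi_j)=-2\log\vp_j+O(1)=\frac\gamma{r_j}+2\log\frac1{r_j}+O(1),
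\]
which is \eqref{large}.
\end{proof}

\end{document}
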